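\documentclass[reqno,10pt,centertags]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\bbR}{\mathbb R}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}

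\title[Complex Potentials, the Index, and the Essential Spectrum]{Schr\"odinger Operators with Bounded Complex Potentials, a Generalized Index per Unit Volume, and the Essential Spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that a Schr\"odinger operator with an arbitrary bounded, measurable, complex-valued potential on $\bbR^n$, $n\geq 2$, has nonempty essential spectrum. Moreover, at high energies the essential spectrum leaves no passage of fixed width between the upper and the lower half-plane: a curve of bounded length that crosses the strip containing the spectrum at energy $\lambda$ comes within $O(1/\log\log\lambda)$ of it. The estimate depends on the potential only through its supremum norm. It holds for all boundary conditions on all open sets containing arbitrarily large balls.

Consequently, the essential spectrum of the propagator separates $0$ from $\infty$, and for real-valued bounded potentials the spectral gaps shrink at a power rate. The proof uses a generalized index of analytic operator-valued functions in which the trace is taken per unit volume.
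\end{abstract}

\maketitle

{\scriptsize\tableofcontents}

\section{Introduction}

Our aim is to show that a bounded complex-valued potential can neither remove the essential spectrum of the Laplacian nor, at high energies, open a passage of fixed width through it. We first describe the results and their background, and then the contents of the individual sections.

Consider the differential expression
\begin{equation}
\cL=-\Delta+q,\quad q\in L^\infty(\Omega),
\end{equation}
on an open set $\Omega\subseteq\bbR^n$, $n\geq2$, where $q$ is complex-valued. For bounded Lipschitz domains, Behrndt, Gesztesy, Holden, and Nichols \cite{BGHN16} extended the index of Gohberg and Sigal \cite{GS71} so as to cover Dirichlet-to-Neumann maps. They expressed differences of algebraic multiplicities of eigenvalues by quantities of the form
\begin{equation}\label{oldindex}
\tr\bigg(\frac1{2\pi i}\oint d\zeta\, M(\zeta)^{-1}\overline{M'(\zeta)}\bigg).
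\end{equation}
Such formulas concern the discrete spectrum. Here we turn to the essential spectrum and assume that $\Omega$ contains arbitrarily large balls, as is the case for $\bbR^n$, exterior domains, half-spaces, and cones. Let $\Sigma$ be the set of all $z\in\bbC$ for which there are $f_j\in C_0^\infty(\Omega)$ with
\begin{equation}\label{Sigma}
\|f_j\|=1,\quad f_j\rightharpoonup0,\quad \|(\cL-z)f_j\|\to0 \quad\text{in } L^2(\Omega).
\end{equation}
The set $\Sigma$ is closed and lies in the strip $|\Im z|\leq\|\Im q\|_\infty$. It belongs to the essential spectrum of every closed extension of $\cL\upharpoonright C_0^\infty(\Omega)$, in particular of all Dirichlet and Robin realizations.

For real-valued $q$, the spectral theorem shows that every $\lambda\geq0$ lies within $\|q\|_\infty$ of $\Sigma$. For complex-valued $q$ this argument is not available, since a large resolvent norm does not imply nearby spectrum. Indeed, $-\Delta+ix_1$ has no spectrum at all \cite{He79}. Existence of spectrum is known under structural assumptions, for instance for decaying potentials (see \cite{EE87}, and \cite{Bo17} for the behavior of their eigenvalues), for periodic potentials (see, e.g., \cite{Ga80}), and for certain operators with compact resolvent \cite{AH15}. We are not aware of an earlier result ensuring that $-\Delta+q$ has any spectrum in $L^2(\bbR^n)$ for general $q\in L^\infty(\bbR^n)$.

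Our main result, Theorem~\ref{main}, contains the following statement. If $\|q\|_\infty\leq1$ and $\lambda$ exceeds a constant depending only on $n$, then every rectifiable curve $\Gamma$ from $\lambda+3i$ to $\lambda-3i$ satisfies
\begin{equation}\label{barrierintro}
\dist(\Gamma,\Sigma)\leq\frac{448\,|\Gamma|}{\log\log\lambda},
\end{equation}
where $|\Gamma|$ is the length of $\Gamma$. No smoothness, decay, periodicity, or ergodicity of $q$ is assumed. It follows that $\Sigma$ is nonempty and that
\begin{equation}\label{consintro}
\sup_{\lambda\geq0}\dist(\lambda,\Sigma)\leq C_n\|q\|_\infty,\qquad
\lim_{\lambda\to\infty}\dist(\lambda,\Re\Sigma)=0.
\end{equation}
It also follows that, for the Dirichlet realization $A_D$ and every real $t\neq0$, the essential spectrum of $e^{-itA_D}$ separates $0$ from $\infty$.

The second assertion in \eqref{consintro} appears to be new even for general real-valued $q\in L^\infty(\bbR^n)$, and in that case we obtain the rate $O(\lambda^{-1/50})$. Classical estimates of gap lengths can be found in \cite{Gl65} and \cite{HP50}. For smooth periodic real potentials there are only finitely many gaps \cite{Pa08}. On the other hand, bounded real potentials can have Cantor spectrum in every dimension \cite{DFG19}, so the right-hand side of \eqref{barrierintro} cannot be replaced by zero. We do not know whether the iterated logarithm is optimal, nor whether $\Sigma$ itself is always uncountable. The exponent $1/50$ has not been optimized.

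In Section~\ref{sec2} we consider the analog of \eqref{oldindex} for analytic functions $M(\cdot)$ with values in a von Neumann algebra with a finite trace $\tau$. The real part of the resulting integral is controlled by the Fuglede--Kadison determinant \cite{FK52}, whose use in non-normal spectral theory goes back to Brown \cite{Br86}. This allows one to continue $\tau(M^{-1}M')$ quantitatively along any channel in which $M(\cdot)$ is invertible, with no bound on the inverse inside the channel. Upper bounds for determinants are combined with function theory in a related way in \cite{MM82} and \cite{Sj00}.

Section~\ref{sec3} treats periodic potentials, with estimates that are uniform in the period. The role of the Dirichlet-to-Neumann map is taken by the Schur complement $M(\cdot)$ of $\cL-\lambda-z$ on a thin spherical shell in momentum space. We show in Theorem~\ref{asym} and Corollary~\ref{cor3} that, for the suitably normalized trace per unit volume, $\tau(M^{-1}M')$ is close to $-i\pi$ above the strip and close to $+i\pi$ below it. Two facts are responsible for this. The potential commutes with translations in momentum, which yields a sum rule of Thomas--Reiche--Kuhn type (cf.\ \cite{HS97}). Furthermore, for $n\geq2$ the shell has small overlap with its distant translates.

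In Section~\ref{sec4} we pass to general potentials by periodizing on large cubes and forming an ultraproduct, in which the effect of the seams disappears. A wide passage through $\Sigma$ would then continue the value $-i\pi$ into the value $+i\pi$, and this contradiction proves \eqref{barrierintro}. The required facts on traces and ultraproducts are collected in Appendix~\ref{sA}.

We close with some notation. The open disc with center $z$ and radius $r$ is $D(z;r)$. We write $P=(P_1,\dots,P_n)=-i\nabla$, and $f(P)$ is the Fourier multiplier with symbol $f$. The characteristic function of a set $S$ is $1_S$. The operator norm is $\|\cdot\|$, and $\|X\|_p=\tau(|X|^p)^{1/p}$, $p=1,2$, for the trace $\tau$ under consideration. The distance to the empty set is infinite. Unless stated otherwise, $C$ denotes constants that depend only on $n$.

\section{A Generalized Index for Functions with Values in a Finite von Neumann Algebra}\label{sec2}

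In this section we introduce the index and prove the continuation estimate on which the main theorem rests.

\begin{hypothesis}\label{h2}
Let $\cM$ be a von Neumann algebra with a faithful normal finite trace $\tau$, let $U\subseteq\bbC$ be open, and let $M:U\to\cM$ be analytic, with $M(z)$ invertible for all $z\in U$.
\end{hypothesis}

\begin{definition}
Assume Hypothesis~\ref{h2}. The \emph{index density} of $M(\cdot)$ is the analytic function
\begin{equation}
F_M(z)=\tau\big(M(z)^{-1}M'(z)\big),\quad z\in U.
\end{equation}
The \emph{generalized index} of $M(\cdot)$ along a closed rectifiable curve in $U$ is the integral of $(2\pi i)^{-1}F_M$ over that curve.
\end{definition}

\begin{example}\label{ex2}
If $\cM$ is a matrix algebra with its usual trace and $M(z)=T-z$, the index along a counterclockwise circle is the total algebraic multiplicity of the enclosed eigenvalues of $T$. If $\cM=L^\infty((-K,K))$ with the Lebesgue integral, and $M(z)$ is multiplication by $t-z$, then $F_M(z)\to-i\pi\sgn(\Im z)$ as $K\to\infty$. Thus continuous spectrum shows up as a jump of $F_M$.
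\end{example}

\begin{lemma}\label{harm}
Assume Hypothesis~\ref{h2}. The function $u(z)=\tau(\log|M(z)|)$ is harmonic in $U$, one has $2\partial_zu=F_M$, and
\begin{equation}\label{upper}
u(z)-u(z_0)\leq\|M(z)-M(z_0)\|\,\big\|M(z_0)^{-1}\big\|_1,\quad z,z_0\in U.
\end{equation}
\end{lemma}

\begin{proof}
Since $2u=\tau(\log(M^*M))$ and $\partial_zM^*=0$,
\[
2\partial_zu=\tau\big((M^*M)^{-1}M^*M'\big)=F_M.
\]
This function is analytic, so $u$ is harmonic. Let $X=M(z)M(z_0)^{-1}$. By \eqref{FK} and $\log t\leq t-1$,
\[
u(z)-u(z_0)=\tau(\log|X|)\leq\|X\|_1-\|I\|_1\leq\|X-I\|_1,
\]
which implies \eqref{upper}.
\end{proof}

In the next result the inverse of $M(\cdot)$ is estimated at a single point only.

\begin{proposition}\label{cont}
Let $\Gamma$ be a curve of length $\ell$ from $z_0$ to $z_1$, let $0<r\leq\ell$, and set $N=\lceil16\ell/r\rceil$. Assume Hypothesis~\ref{h2} with $U=\{z\in\bbC\,|\,\dist(z,\Gamma)<r\}$. Suppose that, for some $A\geq1$ and $\varepsilon\in(0,1]$,
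\begin{gather*}
\big\|M(z_0)^{-1}\big\|_1\leq A,\qquad \|M(z)-M(z_0)\|\leq2|z-z_0|,\quad z\in U,\\
|F_M(z)+i\pi|\leq\varepsilon,\quad z\in D(z_0;r).
\end{gather*}
Then
\begin{equation}\label{contest}
|F_M(z_1)+i\pi|\leq4^NA\,\varepsilon^{2^{-N}}.
\end{equation}
\end{proposition}

\begin{proof}
For $z\in U$ one has $|z-z_0|\leq2\ell$. By Lemma~\ref{harm}, the function $v=4\ell A+u(z_0)-u$ is therefore harmonic and nonnegative in $U$, with $v(z_0)=4\ell A$ and $|\nabla v|=|F_M|$.

Choose points $w_0=z_0,w_1,\dots,w_N=z_1$ on $\Gamma$ with $|w_{j+1}-w_j|\leq r/16$. Harnack's inequality in $D(w_j;r)$ gives $v(w_{j+1})\leq2v(w_j)$. The Poisson representation of $v$ in the same disc gives
\[
|F_M(z)|\leq\frac{2r\,v(w_j)}{(r-|z-w_j|)^2}\leq\frac4r\,2^N4\ell A\leq N2^NA,\quad |z-w_j|\leq r/4.
\]
Since $N\geq16$, it follows that $|F_M+i\pi|\leq B:=4^NA$ on these discs.

Let $m_j$ be the supremum of $|F_M+i\pi|$ on $D(w_j;r/16)$. Because $D(w_{j+1};r/16)\subset D(w_j;r/8)$, the three circles theorem with radii $r/16$, $r/8$, $r/4$ yields $m_{j+1}\leq(Bm_j)^{1/2}$. Hence $m_N\leq B(\varepsilon/B)^{2^{-N}}\leq B\varepsilon^{2^{-N}}$.
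\end{proof}

\section{Periodic Complex Potentials and the Weyl Function of an Energy Shell}\label{sec3}

We now compute the index density for periodic Schr\"odinger operators at high energies. It is essential that no constant depends on the period or on the regularity of the potential.

\begin{hypothesis}\label{h3}
Let $n\geq2$, $L>0$, and $0<h\leq1$. Let $q\in L^\infty(\bbR^n)$ be $L\bbZ^n$-periodic with $\|q\|_\infty\leq1$ and $\|\Im q\|_\infty\leq h$, and let $H=-\Delta+q$ with domain $H^2(\bbR^n)$. Let $\lambda=K^7$ with $K\geq64$.
\end{hypothesis}

We introduce the shifted free energy, the shell, and the corresponding projections,
\begin{equation}
E=-\Delta-\lambda,\quad \cS=\big\{\xi\in\bbR^n\,\big|\,\big||\xi|^2-\lambda\big|\leq K\big\},\quad \Pi=1_{\cS}(P),\quad \Pi^\perp=I-\Pi.
\end{equation}
Let $\cN$ be the algebra of bounded $L\bbZ^n$-periodic operators in $L^2(\bbR^n)$. Let $\tau$ be the trace per unit volume \eqref{tau}, with the normalization $\varrho=\frac12|\mathbb S^{n-1}|\lambda^{n/2-1}$. In polar coordinates, \eqref{taumult} gives
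\begin{equation}\label{dos}
\tau(f(E)\Pi)=\int_{-K}^Kdt\,(1+t/\lambda)^{n/2-1}f(t).
\end{equation}
In particular, $\tau$ is a finite trace on $\Pi\cN\Pi$, and $\tau(\Pi)\leq CK$ is independent of $L$.

For $|z|<K/4$, the operator $\Pi^\perp(E+q-z)\Pi^\perp$ is boundedly invertible in $\ran(\Pi^\perp)$. We denote its inverse, extended by zero, by $R^\perp(z)$. Then $\|R^\perp(z)\|\leq(3K/4-1)^{-1}\leq2/K$. The following two functions are the counterparts of the Poisson operator and the Dirichlet-to-Neumann map.

\begin{definition}\label{defM}
Assume Hypothesis~\ref{h3}. For $|z|<K/4$, set
\begin{gather}
\gamma(z)=\Pi-R^\perp(z)q\Pi,\qquad S(z)=\Pi qR^\perp(z)q\Pi,\\
M(z)=(E-z)\Pi+\Pi q\Pi-S(z)\in\Pi\cN\Pi.
\end{gather}
\end{definition}

\begin{lemma}\label{schur}
Assume Hypothesis~\ref{h3} and let $|z|<K/4$. Then the following hold:\\[1mm]
$(i)$ $\Pi\gamma(z)=\Pi$, $\|\gamma(z)\|\leq2$, and $(H-\lambda-z)\gamma(z)=M(z)$.\\[1mm]
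$(ii)$ $M(\cdot)$ is analytic, $\|S(z)\|\leq2/K$, $\|M(z)\|\leq2K$, and $\|M'(z)+\Pi\|\leq4/K^2$.\\[1mm]
$(iii)$ If $|\Im z|>h$, then $R(z)=(H-\lambda-z)^{-1}$ exists and $\|R(z)\|\leq(|\Im z|-h)^{-1}$. Moreover, $M(z)$ is invertible in $\Pi\cN\Pi$, with inverse $G(z)=\Pi R(z)\Pi$.
\end{lemma}

\begin{proof}
The last identity in $(i)$ follows by applying $\Pi$ and $\Pi^\perp$ to both sides. The remaining assertions in $(i)$ and $(ii)$ follow from the bound on $R^\perp(z)$ and from $S'(z)=\Pi qR^\perp(z)^2q\Pi$. The bound in $(iii)$ holds since $H$ differs from the self-adjoint operator $-\Delta+\Re q$ by at most $h$ in norm. Finally, $(i)$ gives $G(z)M(z)=\Pi$, and a left inverse in a finite algebra is an inverse.
\end{proof}

The next two lemmas use that $q$ is a multiplication operator. We abbreviate $\omega_j=\lambda^{-1/2}P_j$, so that $\sum_j\omega_j^2=I+E/\lambda$.

\begin{lemma}\label{sumrule}
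Assume Hypothesis~\ref{h3}, and let $\psi\in C_0^\infty(\bbR)$ and $|\Im z|>h$. Then, with $R=(H-\lambda-z)^{-1}$,
\begin{equation}\label{sr}
\sum_{j=1}^n\tau\big(\psi(E)\omega_jR\,\omega_jR\big)
=\tau\Big(\Big[\psi'(E)(I+E/\lambda)+\frac n{2\lambda}\psi(E)\Big]R\Big).
\end{equation}
\end{lemma}

\begin{proof}
Let $X_j(\xi)=(2\lambda)^{-1}\xi_j\psi(|\xi|^2-\lambda)$. The Bloch fibers of $R$ are $R_\theta=((P+\theta)^2+q-\lambda-z)^{-1}$, and
\[
\partial_{\theta_j}R_\theta=-2R_\theta(P_j+\theta_j)R_\theta.
\]
Locally in $\theta$, the operators $X_j(P+\theta)$ involve only a fixed finite set of Fourier modes. Hence $\theta\mapsto\tr(X_j(P+\theta)R_\theta)$ is smooth. It is periodic with respect to the dual lattice, so the integral of its $\theta_j$-derivative over a period cell vanishes. Summing over $j$, one obtains
\[
\tau\big((\operatorname{div}X)(P)R\big)=2\sum_j\tau\big(X_j(P)RP_jR\big),
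\]
which is \eqref{sr}.
\end{proof}

\begin{lemma}\label{comm}
Assume Hypothesis~\ref{h3}. Then $\|[\omega_j,\Pi q\Pi]\|_2\leq C/K$ for $1\leq j\leq n$.
\end{lemma}

\begin{proof}
Write $q(x)=\sum_p\widehat q(p)e^{ip\cdot x}$, where $p$ runs through the dual lattice. By Parseval's identity, $\sum_p|\widehat q(p)|^2\leq1$. By \eqref{HS},
\begin{equation}\label{commHS}
\|[\omega_j,\Pi q\Pi]\|_2^2=\sum_p|\widehat q(p)|^2\,\frac{p_j^2}{\lambda}\,\frac{|\cS\cap(\cS-p)|}{\varrho}.
\end{equation}
Only $0<|p|\leq3\lambda^{1/2}$ contributes. If $\xi$ and $\xi+p$ both lie in $\cS$, then $|2\xi\cdot p+|p|^2|\leq2K$. For fixed $|\xi|$, this confines the cosine of the angle between $\xi$ and $p$ to an interval of length $s\leq4K\lambda^{-1/2}|p|^{-1}$. Since $n\geq2$, the corresponding part of the unit sphere has measure at most $Cs^{1/2}$. As $|\cS|\leq CK\varrho$, the coefficient of $|\widehat q(p)|^2$ in \eqref{commHS} is at most
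\[
CK\,\frac{|p|^2}\lambda\Big(\frac K{\lambda^{1/2}|p|}\Big)^{1/2}\leq CK^{3/2}\lambda^{-1/2}=CK^{-2}.\qedhere
\]
\end{proof}

We can now show that the jump in Example~\ref{ex2} persists in the presence of the potential.

\begin{theorem}\label{asym}
Assume Hypothesis~\ref{h3}. If $|\Re z|\leq1$ and $2h\leq|\Im z|\leq K^{1/2}$, then
\begin{equation}\label{asymest}
\big|\tau(G(z))-i\pi\sgn(\Im z)\big|\leq Ch^{-3}K^{-1/2},\qquad \|G(z)\|_1\leq Ch^{-1}\log K.
\end{equation}
\end{theorem}

\begin{proof}
We proceed in four steps. All points $z$ under consideration satisfy $|z|\leq2K^{1/2}$ and $|z|<K/4$. We suppress the argument $z$ and write $R_0=(E-z)^{-1}$. Fix an even function $\psi_0\in C_0^\infty((-1,1))$ with $0\leq\psi_0\leq1$ and $\psi_0=1$ on $[-1/2,1/2]$. Let $\psi(t)=\psi_0(t/K)$ and $\Psi=\psi(E)$, so that $\Psi=\Psi\Pi$.\\[1mm]
\emph{Step 1. Preliminary bounds.} One has $\|R\|\leq1/h$. With $z'=z+i\sgn(\Im z)$, the resolvent identity reads
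\[
R=\big(I-R(q+z'-z)\big)(E-z')^{-1}=(E-z')^{-1}\big(I-(q+z'-z)R\big).
\]
The factors in large parentheses have norm at most $3/h$. Since $|\Im z'|\geq1$, formula \eqref{dos} gives
\begin{equation}\label{basic}
\|R\Pi\|_2+\|\Pi R\|_2\leq C/h,\qquad \|R\Pi\|_1\leq Ch^{-1}\log K.
\end{equation}
This proves the second bound in \eqref{asymest}.

Next, let $\Pi_1$ be the spectral projection of $E$ for $K/2\leq|t|\leq K$. Then $\|\Pi_1R_0\|_1\leq C$ and $\|\Pi_1R_0\|_2^2\leq C/K$. From
\begin{equation}\label{born}
R-R_0=-R_0(q-qRq)R_0
\end{equation}
one obtains
\begin{equation}\label{outer}
\|\Pi_1(R-R_0)\Pi_1\|_1\leq C/(hK),\qquad \|\Pi_1R\Pi_1\|_1\leq C/h.
\end{equation}
Since $\psi$ is even, \eqref{dos} yields $|\tau((\Pi-\Psi)R_0)|\leq C(|z|/K+K/\lambda)$. Together with \eqref{outer} and $\Pi-\Psi=(\Pi-\Psi)\Pi_1$, this shows that
\begin{equation}\label{cutoff}
|\tau(G)-\tau(\Psi R)|\leq Ch^{-1}K^{-1/2}.
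\end{equation}
\emph{Step 2. Reduction of the sum rule to the shell.} We have $\psi'(E)=\psi'(E)\Pi_1$ and $|\psi'|\leq C/K$. By \eqref{basic} and \eqref{outer}, the right-hand side of \eqref{sr} is therefore at most $C/(hK)$ in modulus.

Let $W$ be $I$ or one of the operators $\omega_j$. Since $R_0$ commutes with $\Pi$, the resolvent identity gives
\[
\Pi R\,W\Pi^\perp R\Pi=\Pi Rq\,\big(R_0^2W\Pi^\perp\big)\,qR\Pi.
\]
The multiplier in parentheses has norm at most $C/K^2$. By \eqref{basic}, the trace norm of the product is at most $C/(hK)^2$. It follows that
\begin{equation}\label{step2}
\Big|\sum_j\tau(\Psi\omega_jG\omega_jG)\Big|+\big|\tau(\Psi R^2)-\tau(\Psi G^2)\big|\leq Ch^{-2}K^{-1}.
\end{equation}
\emph{Step 3. The derivative of $\tau(\Psi R)$.} On $\ran(\Pi)$ the operators $\omega_j$ have norm at most $2$, and
\begin{equation}\label{step3}
\sum_j\tau(\Psi\omega_jG\omega_jG)=\tau(\Psi G^2)+\lambda^{-1}\tau(\Psi EG^2)+\sum_j\tau\big(\Psi\omega_j[G,\omega_j]G\big).
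\end{equation}
The second term on the right is bounded by $CK\lambda^{-1}h^{-2}$. By Lemma~\ref{schur}\,$(iii)$,
\[
[G,\omega_j]=G[\omega_j,M]G=G[\omega_j,\Pi q\Pi]G-G[\omega_j,S]G.
\]
Hence, by H\"older's inequality and Lemma~\ref{comm}, each summand in the last term of \eqref{step3} is bounded by
\[
C\|G\|^2\|G\|_2\,\|[\omega_j,\Pi q\Pi]\|_2+C\|G\|\,\|G\|_2^2\,\|S\|\leq Ch^{-3}K^{-1}.
\]
Combining this with \eqref{step2}, we arrive at
\begin{equation}\label{deriv}
\Big|\frac d{dz}\tau(\Psi R(z))\Big|=|\tau(\Psi R^2)|\leq Ch^{-3}K^{-1}.
\end{equation}
\emph{Step 4. The value of the trace.} Let $z_*=\Re z+iK^{1/2}\sgn(\Im z)$. At this point $\|R\|\leq1$ and $\|\Pi R_0\|_2^2\leq CK^{-1/2}$. By \eqref{born} and \eqref{dos},
\[
\tau(G(z_*))=\int_{-K}^K\frac{dt}{t-z_*}+O(K^{-1/2})=i\pi\sgn(\Im z)+O(K^{-1/2}).
\]
Now integrate \eqref{deriv} along the vertical segment from $z_*$ to $z$, whose length is at most $K^{1/2}$, and use \eqref{cutoff} at both endpoints. This gives the first bound in \eqref{asymest}.
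\end{proof}

The following consequence supplies the data required in Proposition~\ref{cont}. Note that the factor $h^{-1}$ is absent from \eqref{cor3b}.

\begin{corollary}\label{cor3}
Assume Hypothesis~\ref{h3} with $h\geq\lambda^{-1/50}$, and let $\lambda$ exceed a sufficiently large constant depending only on $n$. Then
\begin{gather}
|F_M(z)\pm i\pi|\leq\lambda^{-1/100},\quad z\in D(\pm3ih;h),\label{cor3a}\\
\big\|M(3ih)^{-1}\big\|_1\leq C\log\lambda.\label{cor3b}
\end{gather}
\end{corollary}

\begin{proof}
One has $h^{-3}K^{-1/2}\leq\lambda^{-2/175}$, and Lemma~\ref{schur} gives $|F_M+\tau(G)|\leq4K^{-2}\|G\|_1$. Hence \eqref{cor3a} follows from Theorem~\ref{asym}.

For $z=iy$ with $3h\leq y\leq3$,
\[
\Im G=\Pi R^*(y-\Im q)R\Pi\geq(y/2)\,G^*G.
\]
Since $\tau(\Im G)\leq4$ by Theorem~\ref{asym}, we get $\|G(iy)\|_2^2\leq8/y$. As $G'=-GM'G$, it follows that $\|G'(iy)\|_1\leq16/y$. Hypothesis~\ref{h3} also holds with $h$ replaced by $1$, so Theorem~\ref{asym} gives $\|G(3i)\|_1\leq C\log K$. Integration over $3h\leq y\leq3$ proves \eqref{cor3b}.
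\end{proof}

\section{General Bounded Potentials and the Essential Spectrum}\label{sec4}

In this section we remove the periodicity assumption and prove the results announced in the introduction.

\begin{hypothesis}\label{h4}
Let $\Omega\subseteq\bbR^n$, $n\geq2$, be an open set containing balls of arbitrarily large radius. Let $q\in L^\infty(\Omega)$ be complex-valued, let $b>0$ satisfy $\|q\|_\infty\leq b$, and let $\Sigma$ be defined by \eqref{Sigma}.
\end{hypothesis}

Suppose for the moment that $b=1$. Fix $\lambda=K^7$, $K\geq64$, and $h\in(0,1]$ with $\|\Im q\|_\infty\leq h$. Choose pairwise disjoint open cubes $Q_j\subset\Omega$, parallel to the axes, with side lengths $L_j\to\infty$. Let $q_j$ be the $L_j\bbZ^n$-periodic extension of $q|_{Q_j}$. Then $q_j$ satisfies Hypothesis~\ref{h3}, and we mark the associated objects $H_j$, $\cN_j$, $\tau_j$, $\gamma_j$, $M_j$ with the index $j$.

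The number $\tau_j(\Pi)$ does not depend on $j$. Let $(\cM,\tau)$ be a tracial ultraproduct of the algebras $(\Pi\cN_j\Pi,\tau_j)$; see Appendix~\ref{sA}. Let
\begin{equation}\label{ultraM}
M(z)=[(M_j(z))_j]\in\cM,\quad |z|<K/4.
\end{equation}
By Lemma~\ref{schur}\,$(ii)$ and Cauchy's estimates, $M(\cdot)$ is analytic, and $\|M'(z)\|\leq2$.

The operators $H_j$ may have spectrum far from $\Sigma$. The next lemma shows that this spurious spectrum does not survive in $\cM$.

\begin{lemma}\label{invert}
Assume Hypothesis~\ref{h4} with $b=1$. If $|z|<K/4$ and $\lambda+z\notin\Sigma$, then the element $M(z)$ in \eqref{ultraM} is invertible in $\cM$.
\end{lemma}

\begin{proof}
Let $\zeta=\lambda+z$. In this proof, constants may depend on $q$, $\lambda$, and $z$, but not on $j$.\\[1mm]
\emph{Step 1.} There is $c>0$ such that, for all sufficiently large $j$,
\begin{equation}\label{lower}
\|(\cL-\zeta)f\|\geq c\|f\|,\quad f\in C_0^\infty(Q_j).
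\end{equation}
Otherwise one could choose a sequence as in \eqref{Sigma} with supports in distinct cubes. By approximation, \eqref{lower} extends to $H^2$-functions with compact support in $Q_j$.

Let $d_j(x)$ be the distance from $x$ to the union of the boundaries of the $L_j\bbZ^n$-translates of $Q_j$, and let $\chi_j=1_{\{d_j<2\}}$. Choose smooth periodic functions $0\leq\eta_j\leq1$ that vanish where $d_j\leq1/2$, equal $1$ where $d_j\geq1$, and have uniformly bounded first and second derivatives. For $f\in H^2(\bbR^n)$, apply \eqref{lower} to $\eta_jf$ on each translate of $Q_j$ and sum the squares. This gives
\[
c\|\eta_jf\|\leq\|(H_j-\zeta)f\|+C\|f\|_{H^1(\{d_j<1\})}.
\]
By Caccioppoli's inequality, the last norm is at most $C(\|\chi_j\Delta f\|+\|\chi_jf\|)$. Since $-\Delta f=(H_j-\zeta)f+(\zeta-q_j)f$, we conclude that
\begin{equation}\label{seam}
\|f\|^2\leq C\big(\|(H_j-\zeta)f\|^2+\|\chi_jf\|^2\big),\quad f\in H^2(\bbR^n).
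\end{equation}
Insert $f=\gamma_j(z)g$ with $g\in\ran(\Pi)$. By Lemma~\ref{schur}\,$(i)$, this yields
\begin{equation}\label{opineq}
\Pi\leq C\big(M_j(z)^*M_j(z)+\gamma_j(z)^*\chi_j\gamma_j(z)\big).
\end{equation}
\emph{Step 2.} We claim that $\|\chi_j\gamma_j(z)\|_2\to0$. The operators
\[
-\Delta\gamma_j(z)=M_j(z)+(\zeta-q_j)\gamma_j(z)
\]
are uniformly bounded. Let $\Pi_T=1_{\{|\xi|\leq T\}}(P)$ for $T>0$. Since $\gamma_j(z)=\gamma_j(z)\Pi$,
\[
\|\chi_j\gamma_j(z)\|_2\leq2\|\chi_j\Pi_T\|_2+\|(I-\Pi_T)\gamma_j(z)\|\,\|\Pi\|_2\leq C\big(T^{n/2}L_j^{-1/2}+T^{-2}\big).
\]
Here we used \eqref{HS} and the fact that the mean value of $\chi_j$ is $O(1/L_j)$. Letting first $j\to\infty$ and then $T\to\infty$ proves the claim.

Consequently, the bounded sequence $\gamma_j(z)^*\chi_j\gamma_j(z)$ represents zero in $\cM$. By \eqref{opineq}, $M(z)^*M(z)\geq C^{-1}I$. Since $\cM$ is finite, $M(z)$ is invertible.
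\end{proof}

We are now in a position to prove the main result.

\begin{theorem}\label{main}
For every $n\geq2$ there is a constant $\Lambda_n>e$ with the following property. Assume Hypothesis~\ref{h4}, let $\lambda\geq\Lambda_nb$, and let
\begin{equation}\label{hrange}
\max\big\{\|\Im q\|_\infty,\ b\,(b/\lambda)^{1/50}\big\}\leq h\leq b.
\end{equation}
Then every rectifiable curve $\Gamma$ from $\lambda+3ih$ to $\lambda-3ih$ satisfies
\begin{equation}\label{barrier}
\dist(\Gamma,\Sigma)\leq\frac{448\,|\Gamma|}{\log\log(\lambda/b)}.
\end{equation}
In particular, $\Sigma\neq\emptyset$, and every closed extension of $\cL\upharpoonright C_0^\infty(\Omega)$ in $L^2(\Omega)$ has nonempty essential spectrum.
\end{theorem}

\begin{proof}
By a dilation we may assume that $b=1$. Put $\ell=|\Gamma|$ and $s=\log\log\lambda$. We choose $\Lambda_n$ so large that $s\geq384$, $3+s<K/4$, and Corollary~\ref{cor3} applies.

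Suppose first that $\ell\leq hs/64$, and set $r=64\ell/s$. Then $r\leq h$ and $r\leq\ell$. We claim that
\begin{equation}\label{short}
\dist(\Gamma,\Sigma)\leq r.
\end{equation}
Assume the contrary. The $r$-neighborhood $U$ of the curve $\Gamma-\lambda$ is contained in $D(0;K/4)$. By Lemma~\ref{invert}, the function $M(\cdot)$ in \eqref{ultraM} is invertible throughout $U$.

For $|\Im z|\geq2h$, the inverses $M_j(z)^{-1}$ are uniformly bounded and represent $M(z)^{-1}$. Hence \eqref{cor3a} and \eqref{cor3b}, which hold for every $j$, also hold for $M(\cdot)$. We may therefore apply Proposition~\ref{cont} with
\[
z_0=3ih,\quad z_1=-3ih,\quad A=C\log\lambda,\quad \varepsilon=\lambda^{-1/100},\quad N=\lceil s/4\rceil.
\]
Since $2^N\leq2(\log\lambda)^{1/4}$, we obtain
\[
|F_M(-3ih)+i\pi|\leq C(\log\lambda)^{3/2}\exp\big(-(\log\lambda)^{3/4}/200\big).
\]
After increasing $\Lambda_n$, the right-hand side is less than $1$. On the other hand, \eqref{cor3a} gives $|F_M(-3ih)-i\pi|\leq1$. This contradiction proves \eqref{short}, and hence \eqref{barrier} for such curves.

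In particular, \eqref{short} applies to the vertical segment of length $6h$, and it shows that $\dist(\lambda+3ih,\Sigma)\leq7h$. If $\ell>hs/64$, it follows that $\dist(\Gamma,\Sigma)\leq7h\leq448\,\ell/s$.
\end{proof}

\begin{corollary}\label{gaps}
Assume Hypothesis~\ref{h4}. Then the following hold:\\[1mm]
$(i)$ $\dist(\lambda,\Sigma)\leq C\|q\|_\infty$ for all $\lambda\geq0$.\\[1mm]
$(ii)$ For $\lambda\geq\Lambda_nb$,
\begin{equation}
\dist(\lambda,\Re\Sigma)\leq C\,\frac{\|\Im q\|_\infty+b\,(b/\lambda)^{1/50}}{\log\log(\lambda/b)}.
\end{equation}
$(iii)$ If $q$ is real-valued, then $\dist(\lambda,\Sigma)\leq Cb\,(b/\lambda)^{1/50}$ for $\lambda\geq\Lambda_nb$.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{main} to the vertical segment, with the smallest $h$ allowed by \eqref{hrange}. This gives $(ii)$. It also gives $(iii)$, since $\Sigma\subset\bbR$ for real-valued $q$.

The choice $h=b$ yields $\dist(\lambda,\Sigma)\leq Cb$ for $\lambda\geq\Lambda_nb$. By the triangle inequality, the same bound with a larger constant holds for all $\lambda\geq0$. Letting $b\downarrow\|q\|_\infty$ proves $(i)$.
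\end{proof}

The next consequence uses that Theorem~\ref{main} applies to arbitrary curves. Let $A_D$ be the sum of the Dirichlet Laplacian on $\Omega$ and $q$. As a bounded perturbation of a self-adjoint operator, it defines a strongly continuous group $e^{-itA_D}$, $t\in\bbR$.

\begin{corollary}\label{prop}
Assume Hypothesis~\ref{h4} and let $t\in\bbR\setminus\{0\}$. The closure $Z$ of $\{e^{-itz}\,|\,z\in\Sigma\}$ is a compact subset of the essential spectrum of $e^{-itA_D}$, and it separates $0$ from $\infty$. In particular, this essential spectrum is uncountable.
\end{corollary}

\begin{proof}
For $z\in\Sigma$ and $f_j$ as in \eqref{Sigma},
\[
\big(e^{-itA_D}-e^{-itz}\big)f_j=-i\int_0^tdt'\,e^{-i(t-t')z}e^{-it'A_D}(A_D-z)f_j\to0.
\]
Hence $Z$ is contained in the essential spectrum. It lies in the annulus $e^{-b|t|}\leq|w|\leq e^{b|t|}$.

Suppose that $0$ belongs to the unbounded component of $\bbC\setminus Z$. Then $e^{3bt}$ and $e^{-3bt}$ can be joined by a polygonal path avoiding $Z\cup\{0\}$. Lift this path under $z\mapsto e^{-itz}$, starting at $3ib$. The lift ends on the line $\Im z=-3b$, and we continue it along that line to $-3ib$. The resulting rectifiable curve $\Gamma_0$ has a positive distance $\delta$ from the closed set $\{z\in\bbC\,|\,e^{-itz}\in Z\}$. This set contains $\Sigma$ and has period $2\pi/|t|$. Therefore
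\[
\dist(\Gamma_0+2\pi m/|t|,\Sigma)\geq\delta,\quad m\in\mathbb N.
\]
For large $m$, this contradicts Theorem~\ref{main} with $h=b$. The last assertion follows since the complement of a countable subset of $\bbC$ is connected.
\end{proof}

\begin{remark}
$(i)$ Only the values of $q$ on the cubes $Q_j$ were used. Theorem~\ref{main} thus provides essential spectrum for any locally bounded potential that is uniformly bounded on some sequence of balls with radii tending to infinity. The potential $ix_1$ shows that an assumption of this kind is needed.\\[1mm]
$(ii)$ The estimate \eqref{barrier} fails for $n=1$. The potential $q(x)=\cos(2\lambda^{1/2}x)$ opens a gap of length $1+o(1)$ centered at $\lambda+o(1)$ as $\lambda\to\infty$.\\[1mm]
$(iii)$ It also fails for general bounded perturbations. The operator $B=\lfloor-\Delta\rfloor+\Delta$ in $L^2(\bbR^n)$ has norm $1$, and the spectrum of $-\Delta+B$ consists of the nonnegative integers.
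\end{remark}

\appendix

\section{Finite Traces, the Trace per Unit Volume, and Ultraproducts}\label{sA}

This appendix records the standard facts used above.

For a faithful normal semifinite trace $\tau$, one has
\[
|\tau(X)|\leq\|X\|_1,\quad \|XY\|_1\leq\|X\|_2\|Y\|_2,\quad \|XYW\|_p\leq\|X\|\,\|Y\|_p\,\|W\|,
\]
and $\|X^*\|_p=\|X\|_p$; see \cite{FK86}. If $\tau$ is finite, then every isometry in the algebra is unitary. By the polar decomposition, every $X$ with $X^*X\geq cI$, $c>0$, is then invertible. Moreover, for invertible $X$ and $Y$, the multiplicativity of the Fuglede--Kadison determinant \cite{FK52} states that
\begin{equation}\label{FK}
\tau(\log|XY|)=\tau(\log|X|)+\tau(\log|Y|).
\end{equation}

Next, let $\cN$ be the von Neumann algebra of bounded operators in $L^2(\bbR^n)$ that commute with the translations by $L\bbZ^n$. The Floquet--Bloch transform represents $B\in\cN$ by a family of operators $B_\theta$ in $L^2(\bbR^n/L\bbZ^n)$. Periodic multiplication operators have constant fibers, and $f(P)$ has the fibers $f(P+\theta)$. For any $\varrho>0$, the formula
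\begin{equation}\label{tau}
\tau(B)=\frac1\varrho\int_{[0,2\pi/L)^n}d^n\theta\,\tr(B_\theta)
\end{equation}
defines a faithful normal semifinite trace on $\cN$. It equals $(2\pi)^n/\varrho$ times the usual trace per unit volume (cf.\ \cite{Sh79}). In particular, for bounded integrable $f$,
\begin{equation}\label{taumult}
\tau(f(P))=\frac1\varrho\int_{\bbR^n}d^n\xi\,f(\xi).
\end{equation}
More generally, let $\beta_p(\xi)$, $p\in(2\pi/L)\bbZ^n$, denote the matrix element of $B$ from the plane wave $e^{i\xi\cdot x}$ to $e^{i(\xi+p)\cdot x}$. Then
\begin{equation}\label{HS}
\|B\|_2^2=\frac1\varrho\sum_p\int_{\bbR^n}d^n\xi\,|\beta_p(\xi)|^2.
\end{equation}

Finally, let $\cM_j$, $j\in\mathbb N$, be von Neumann algebras with faithful normal traces $\tau_j$ of the same finite total mass, and let $\mathcal U$ be a free ultrafilter on $\mathbb N$. The tracial ultraproduct $\cM$ is the quotient of the $C^*$-algebra of norm bounded sequences $(X_j)_j$, $X_j\in\cM_j$, by the ideal of sequences with $\lim_{\mathcal U}\|X_j\|_2=0$. It is a von Neumann algebra with the faithful normal finite trace
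\[
\tau([(X_j)_j])=\lim_{\mathcal U}\tau_j(X_j);
\]
see \cite[Appendix~A]{SS08}. The quotient map is a unital $*$-homomorphism. It therefore preserves operator inequalities and absolute values, and $\|[(X_j)_j]\|_1=\lim_{\mathcal U}\|X_j\|_1$.

\begin{thebibliography}{99}

\bibitem{AH15} Y.~Almog and B.~Helffer, \emph{On the spectrum of non-selfadjoint Schr\"odinger operators with compact resolvent}, Comm. Partial Differential Equations \textbf{40} (2015), 1441--1466.

\bibitem{BGHN16} J.~Behrndt, F.~Gesztesy, H.~Holden, and R.~Nichols, \emph{Dirichlet-to-Neumann maps, abstract Weyl--Titchmarsh $M$-functions, and a generalized index of unbounded meromorphic operator-valued functions}, J. Differential Equations \textbf{261} (2016), 3551--3587.

\bibitem{Bo17} S.~B\"ogli, \emph{Schr\"odinger operator with non-zero accumulation points of complex eigenvalues}, Comm. Math. Phys. \textbf{352} (2017), 629--639.

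\bibitem{Br86} L.~G.~Brown, \emph{Lidskii's the type II case}, in Geometric Methods in Operator Algebras (Kyoto, 1983), Pitman Res. Notes Math. Ser., Vol.~123, Longman, 1986, pp.~1--35.

\bibitem{DFG19} D.~Damanik, J.~Fillman, and A.~Gorodetski, \emph{Multidimensional almost-periodic Schr\"odinger operators with Cantor spectrum}, Ann. Henri Poincar\'e \textbf{20} (2019), 1393--1402.

\bibitem{EE87} D.~E.~Edmunds and W.~D.~Evans, \emph{Spectral Theory and Differential Operators}, Clarendon Press, Oxford, 1987.

\bibitem{FK86} T.~Fack and H.~Kosaki, \emph{Generalized $s$-numbers of $\tau$-measurable operators}, Pacific J. Math. \textbf{123} (1986), 269--300.

\bibitem{FK52} B.~Fuglede and R.~V.~Kadison, \emph{Determinant theory in finite factors}, Ann. of Math. \textbf{55} (1952), 520--530.

\bibitem{Ga80} M.~G.~Gasymov, \emph{Spectral analysis of a class of second-order non-self-adjoint differential operators}, Funct. Anal. Appl. \textbf{14} (1980), 11--15.

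\bibitem{Gl65} I.~M.~Glazman, \emph{Direct Methods of Qualitative Spectral Analysis of Singular Differential Operators}, Israel Program for Scientific Translations, Jerusalem, 1965.

\bibitem{GS71} I.~C.~Gohberg and E.~I.~Sigal, \emph{An operator generalization of the logarithmic residue theorem and the theorem of Rouch\'e}, Math. USSR Sbornik \textbf{13} (1971), 603--625.

\bibitem{HS97} E.~M.~Harrell and J.~Stubbe, \emph{On trace identities and universal eigenvalue estimates for some partial differential operators}, Trans. Amer. Math. Soc. \textbf{349} (1997), 1797--1809.

\bibitem{HP50} P.~Hartman and C.~R.~Putnam, \emph{The gaps in the essential spectra of wave equations}, Amer. J. Math. \textbf{72} (1950), 849--862.

\bibitem{He79} I.~W.~Herbst, \emph{Dilation analyticity in constant electric field. I. The two body problem}, Comm. Math. Phys. \textbf{64} (1979), 279--298.

\bibitem{MM82} A.~S.~Markus and V.~I.~Matsaev, \emph{Comparison theorems for spectra of linear operators, and spectral asymptotics}, Trudy Moskov. Mat. Obshch. \textbf{45} (1982), 133--181.

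\bibitem{Pa08} L.~Parnovski, \emph{Bethe--Sommerfeld conjecture}, Ann. Henri Poincar\'e \textbf{9} (2008), 457--508.

\bibitem{Sh79} M.~A.~Shubin, \emph{The spectral theory and the index of elliptic operators with almost periodic coefficients}, Russian Math. Surveys \textbf{34} (1979), no.~2, 109--157.

\bibitem{SS08} A.~M.~Sinclair and R.~R.~Smith, \emph{Finite von Neumann Algebras and Masas}, London Math. Soc. Lecture Note Ser., Vol.~351, Cambridge University Press, 2008.

\bibitem{Sj00} J.~Sj\"ostrand, \emph{Asymptotic distribution of eigenfrequencies for damped wave equations}, Publ. Res. Inst. Math. Sci. \textbf{36} (2000), 573--611.

\end{thebibliography}

\end{document}
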